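\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmpl}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[A Le Calvez--Yoccoz theorem for monotone manifolds]{Equivariant Floer cohomology and a Le Calvez--Yoccoz theorem for monotone symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed monotone symplectic manifold with minimal Chern number $N\ge2$. We prove that a Hamiltonian diffeomorphism of $M$ with finitely many periodic points has $N$ periodic orbits that are joined by a continuum of compact invariant sets, and whose mean indices have irrational differences. Consequently every Hamiltonian diffeomorphism of $M$ has infinitely many compact invariant sets, and none is minimal off a finite set. We assume nothing about nondegeneracy or the quantum product. For $N=1$ we find two such orbits, unless the quantum connection has unipotent formal monodromy. The proof carries the quantum connection over to $\Z/p$-equivariant Floer cohomology by the equivariant PSS isomorphism.
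\end{abstract}

\maketitle

\section{Introduction}

In what follows $(M,\omega)$ is a closed connected monotone symplectic manifold of dimension $2n$, scaled so that $\omega=c_1$ on $\pi_2(M)$, and $c_1(\pi_2(M))=N\Z$ with $N\ge1$. Equivariance is with respect to $\Z/p$ acting by loop rotation, for a large prime $p$.

Le Calvez and Yoccoz \cite{LY} proved that no homeomorphism of $S^2$ is minimal on the complement of a finite invariant set. Their argument turns on whether a periodic orbit is \emph{locally maximal}, meaning that it is the largest invariant set in some neighbourhood of itself. In higher dimensions, Ginzburg and G\"urel \cite{GG18} showed that no fixed point of a Hamiltonian pseudo-rotation of $\mathbb{CP}^n$ is locally maximal; see also \cite{All}. Their method comes from \cite{GG14}, and needs a large minimal Chern number together with a specific relation in quantum cohomology. Cristofaro-Gardiner and Prasad \cite{CP} obtained much more general statements in dimensions two and three. We prove the following.

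\begin{thm}\label{thm:main}
Suppose that $N\ge2$, and let $\phi$ be a Hamiltonian diffeomorphism of $M$ with finitely many periodic points. Then $\phi$ has $N$ distinct periodic orbits such that:
\begin{enumerate}
\item they all belong to one family of compact $\phi$-invariant sets that is compact and connected in the Hausdorff metric;
\item their mean indices per unit time have pairwise irrational differences.
\end{enumerate}
In particular none of them is locally maximal.
\end{thm}

The periodic points may be degenerate. The number $N$ is attained by a generic rotation of $\mathbb{CP}^n$.

For $N=1$ we must exclude manifolds of \emph{unipotent type} (Definition \ref{defn:unip}). These are the manifolds whose quantum connection has unipotent formal monodromy, however it is twisted.

\begin{thm}\label{thm:one}
Suppose that $N=1$ and that $M$ is not of unipotent type. Then a Hamiltonian diffeomorphism of $M$ with finitely many periodic points has two distinct periodic orbits satisfying (1) and (2).
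\end{thm}

\begin{corollary}\label{cor:main}
Let $M$ be as in either theorem, and let $\phi$ be any Hamiltonian diffeomorphism of $M$.
\begin{enumerate}
\item $\phi$ has infinitely many compact invariant sets, and is not minimal on the complement of any finite invariant set.
\item $\phi$ has at least $\max(N,2)$ periodic orbits.
\item If no periodic point has a Floquet multiplier $e^{2\pi i\alpha}$ with $\alpha$ real and irrational, then $\phi$ has infinitely many periodic points.
\end{enumerate}
\end{corollary}

The usual route from equivariant Floer theory to dynamics is Wilkins's theorem \cite{W} that the equivariant PSS isomorphism matches the quantum Steenrod square with Seidel's equivariant pair-of-pants product \cite{Sei15}. Its present reach is described in \cite{BSWX}, where the applications of quantum Steenrod operations assume that the map is homologically minimal, has finite order, or has only hyperbolic periodic points. We use the pair-of-pants product only locally, and pass the quantum connection through the PSS isomorphism instead.

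Section \ref{sec:prelim} collects the background. It includes the fact that Floer trajectories of small energy converge to connected families of invariant sets, an idea taken from \cite{FH,CP} and from the crossing energy argument of \cite{GG14}.

In Section \ref{sec:conn} we construct a connection on $\Z/p$-equivariant Floer cohomology. It is a variant of Seidel's $S^1$-equivariant connection \cite{Sei18}, which goes back to Givental's picture \cite{Giv95}. Because an iterated Hamiltonian is exactly $\Z/p$-symmetric, our version respects the action filtration.

In Section \ref{sec:iter} we choose an iterate whose mean indices are almost integers, with prescribed residues mod $p$. We show that the connection is triangular unless there are long chains of trajectories of small energy. The grouping of orbits by augmented action is from \cite{GG09}, and the count of degrees against $N$ is in the spirit of \cite{Sch,GG14}.

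In Section \ref{sec:two} we prove Theorem \ref{thm:main}. Triangularity forces the unit to satisfy an Euler differential equation. Its indicial roots then produce a symplectically degenerate extremum, and hence infinitely many periodic points. In Section \ref{sec:one} we let $p\to\infty$ to prove Theorem \ref{thm:one}, and give examples. We do not settle the case of unipotent type, nor the non-monotone case.

\section{Preliminaries}\label{sec:prelim}

\subsection{Floer cohomology}
Let $\F=\overline{\F}_p$ with $p$ odd, and let $\Lambda=\F[q^{N},q^{-N}]$ with $|q|=2$. Fix a compatible almost complex structure $J$ and a character $\zeta:H_2(M;\Z)\to\F^\times$. The character is trivial except in the proof of Theorem \ref{thm:one}.

The Floer complex is generated by capped contractible orbits $\bar x$. Gluing a sphere $A$ to the capping multiplies a generator by $\zeta(A)q^{c_1(A)}$. Trajectories run from the input at $s=-\infty$ to the output at $s=+\infty$, and raise the action $\mathcal A$ by their energy. A minimum of a small Morse function has degree $0$.

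We write $\delta(\bar x)$ for half of the mean index, so that a nondegenerate $\bar x$ has degree in $[2\delta(\bar x),2\delta(\bar x)+2n]$. Both $\mathcal A$ and $\delta$ are homogeneous under iteration, and multiplication by $q^d$ adds $d$ to both. Hence the \emph{level}
$$\ell(x)=\mathcal A(\bar x)-\delta(\bar x)$$
does not depend on the capping.

Let $HF^I$ denote Floer cohomology in the action window $I$, and let $\#$ denote concatenation. Degenerate Hamiltonians are replaced by sufficiently small perturbations. The next lemma is the argument of Kislev and Shelukhin \cite{KS}.

\begin{lemma}\label{lem:KS}
Suppose that the unit of $HF(F)$ is represented by a cocycle all of whose terms have action at least $c+1$. Then there is $c_F\ge0$ such that, for all $G$ and $I$, the natural map $HF^I(G)\to HF^{I-c_F}(G)$ factors through $HF^{I+c}(G\#F)$ by maps of degree zero.
\end{lemma}
\begin{proof}
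Multiply first by the given cocycle $z$, and then by a cocycle $z'$ representing the unit for the inverse of $F$. The product is filtered, and associative up to filtered homotopy, with arbitrarily small errors. The class of $z\cdot z'$ is the unit, and a cochain exhibiting this has action bounded below independently of $G$.
\end{proof}

\subsection{Equivariant Floer cohomology}\label{sub:eq}
We use the Morse-theoretic model of \cite{Sei15,W,SZ}, over a finite-dimensional lens space. Let $\xi=e^{2\pi i/p}$ act on $S^{2r-1}\subset\mathbb C^r$, with quotient $B$. Choose a Morse--Smale function on $B$ with one critical point of each index $0,\dots,2r-1$, and lift it to the sphere.

Let $k=pk'$. Let $G$ be a $k'$-periodic Hamiltonian whose contractible $k$-periodic orbits are nondegenerate. Choose generic compatible $J_{w,t}$, for $w\in S^{2r-1}$ and $t\in\R/k\Z$, with $J_{\xi w,t+k'}=J_{w,t}$. We consider pairs $(w,v)$, where $w$ is an upward gradient line on the sphere and $v:\R\times\R/k\Z\to M$ solves
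\begin{equation}\label{eq:floer}
\partial_sv+J_{w(s),t}(\partial_tv-X_G)=0.
\end{equation}
The group acts freely by $(w,v)\mapsto(\xi w,v(\cdot,\cdot-k'))$. All counts are signed counts modulo this action.

The complex $C$ is generated by pairs of a critical point and a capped orbit, modulo $\Z/p$. Its differential counts solutions up to translation. It is filtered by the Morse index in $B$. The quotient of index $0$ is the ordinary Floer complex, and we call the quotient map the \emph{restriction}.

Fix a generic complex linear form $\sigma$ on $\mathbb C^r$. Counting parametrised solutions with $\sigma(w(0))=0$ defines a chain map $U$ of degree two. This is the cap product with a generator $u$ of $H^2(B;\F)$, and we write $u$ for the induced map on cohomology. Since $U$ raises the Morse index by at least two, $U^r=0$ and the restriction kills the image of $U$. Recall that $H^*(B;\F)=\F[u,\theta]/(u^r,\theta^2)$ with $|\theta|=1$.

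The equivariant PSS map of \cite[Section 4]{W}, with $\Z/2$ replaced by $\Z/p$, is a map
$$\Psi:H^*(M;\F)\otimes H^*(B;\F)\otimes\Lambda\longrightarrow H^*(C).$$
It counts pairs $(w,v)$ for which the Hamiltonian term is switched off, and $J_{w,t}$ is constant, when $s\ll0$. The map $v$ then extends over $s=-\infty$, and its value there is constrained by the input. The index filtration compares $\Psi$ with the ordinary PSS map, and shows that it is an isomorphism.

\subsection{Local Floer cohomology}
Let $\bar x$ be a capped one-periodic orbit of $H$, all of whose iterates are isolated, and let $\phi$ be the time-one map. We use three known results.

\begin{itemize}
\item[(L1)] If no eigenvalue of $d\phi_x$ other than $1$ is a root of unity, then $\dim HF_{loc}(\bar x^k)$ does not depend on $k$ \cite[Theorem 1.1]{GG10}. This holds over any field.
\item[(L2)] The local equivariant pair-of-pants product is an isomorphism on Tate cohomology. In particular, the local equivariant cohomology of $\bar x^{pk'}$, formed over $S^\infty$, has rank $2\dim HF_{loc}(\bar x^{k'})$ over $\F[[u]]$. See \cite{SZ} and \cite{BSWX}.
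\item[(L3)] If $\delta(\bar x^k)=0$ and $HF^0_{loc}(\bar x^k)\ne0$, then $\phi$ has infinitely many periodic points \cite[Theorem 1.18]{GG09}; see also \cite[Theorem 1.17]{BSWX}. Such an orbit is a symplectically degenerate extremum, and inverting $\phi$ exchanges minima with maxima. The condition says that a generating function has a strict local extremum \cite{GG10}, so it does not depend on the field.
\end{itemize}

\begin{lemma}\label{lem:local}
Under the hypothesis of (L1), the local equivariant cohomology of $\bar x^k$ over $B$ is isomorphic to $HF_{loc}(\bar x^k)\otimes H^*(B;\F)$ as a graded $\F[u]$-module.
\end{lemma}
\begin{proof}
The complex over $B$ is the reduction mod $u^r$ of the complex over $S^\infty$. By (L1) and (L2), its cohomology has dimension at least $2r\dim HF_{loc}(\bar x^k)$. This is the dimension of the first page of the spectral sequence of the index filtration. So all differentials vanish. In particular $\Z/p$ acts trivially on $HF_{loc}(\bar x^k)$, and $U$ acts on the associated graded module through $H^*(B;\F)$. That module is free over $\F[u]/u^r$, and any homogeneous lift of a basis is a basis.
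\end{proof}

\subsection{The quantum connection}
Let $*$ be the quantum product, with spheres in the class $A$ weighted by $\zeta(A)q^{c_1(A)}$. Let $\mu$ multiply $H^j(M)$ by $j/2$. After setting $q=1$, define
\begin{equation}\label{eq:qconn}
\D=u^2\partial_u+u\mu-c_1*,\qquad \partial=u^{-1}\D.
\end{equation}
These formulas make sense over any field of characteristic other than $2$.

\begin{defn}\label{defn:unip}
$M$ is of \emph{unipotent type} if, for every $\zeta:H_2(M;\Z)\to\overline\Q^\times$, the connection $\partial$ on $H^{even}(M;\overline\Q)((u))$ is an iterated extension of rank one connections $u\partial_u-c/u$ with $c\in\overline\Q$.
\end{defn}

\subsection{Trajectories of small energy}
Let $\mathcal K$ be the space of nonempty compact subsets of $M$, with the Hausdorff metric.

\begin{lemma}\label{lem:limit}
Suppose that the time-one map $\phi$ of $H$ has finitely many periodic points, and let $x_1,\dots,x_j$ be fixed points. Suppose that there are integers $k_i$ and broken $k_i$-periodic Floer trajectories of $(H,J)$ which have all of $x_1^{k_i},\dots,x_j^{k_i}$ among their asymptotic orbits, and whose energies tend to $0$. Then some compact connected subset of $\mathcal K$ consists of $\phi$-invariant sets and contains $\{x_1\},\dots,\{x_j\}$.
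\end{lemma}
\begin{proof}
Over all components $v$ of the $i$-th trajectory, $\sup|\partial_sv|$ tends to $0$ as $i\to\infty$. Otherwise we could lift to $\R^2$ and translate by $\R\times\Z$, which preserves the equation. Gromov--Floer compactness on a fixed disc would then give a bubble or a limit of positive energy.

The finite sets $S(s)=\{v(s,t):t\in\Z/k_i\}$ therefore satisfy $\mathrm{dist}(\phi S(s),S(s))\to0$ uniformly. They depend continuously on $s$, and converge at the ends of each component. So they trace out a path in $\mathcal K$ through $\{x_1\},\dots,\{x_j\}$. Since $\mathcal K$ is compact, a subsequence of the images of these paths has a Hausdorff limit. This limit is connected, and each of its members satisfies $\phi S=S$.
\end{proof}

\section{The equivariant connection}\label{sec:conn}

Keep the notation of Section \ref{sub:eq}. Let $\Omega\subset M$ be a generic cooriented submanifold of codimension two, dual to $c_1$ and disjoint from the orbits of $G$. For a capped loop $\bar\gamma$ that avoids $\Omega$, let $\nu(\bar\gamma)\in\Z$ be the intersection number of the capping with $\Omega$. Thus $\nu(q^d\bar\gamma)=\nu(\bar\gamma)+d$.

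Where $\sigma(w)\ne0$, put $\tau(w)=k\arg\sigma(w)/2\pi\in\R/k\Z$. Then $\tau(\xi w)=\tau(w)+k'$, so both of the conditions below are $\Z/p$-invariant.

\begin{defn}
We set $\nabla=\iota+\kappa$, where:
\begin{itemize}
\item $\iota$ counts parametrised solutions of \eqref{eq:floer} with $\sigma(w(0))\neq0$ and $v(0,\tau(w(0)))\in\Omega$;
\item $\kappa$ counts parametrised solutions with $\sigma(w(0))=0$, each weighted by $\nu(v(0,\cdot))$. The loop $v(0,\cdot)$ carries the capping induced from the input.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:conn}
For a suitable coorientation of $\{\sigma=0\}$, which fixes the sign of $u$, the following hold.
\begin{enumerate}
\item $\nabla$ is a chain map of degree two, and $\nabla q^d=q^d(\nabla+d\cdot U)$.
\item $\nabla$ commutes with $U$ up to a homotopy that counts solutions of \eqref{eq:floer}.
\item On the local complex of a capped orbit $\bar x$ disjoint from $\Omega$, we have $\nabla=\nu(\bar x)U$.
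\item $\Psi$ is $u$-linear, and $\nabla\circ\Psi=\Psi\circ(uq\partial_q+c_1*)$.
\end{enumerate}
\end{prop}

\begin{proof}
We only use constrained moduli spaces of dimension at most one. By monotonicity, a sphere bubble lowers the dimension by at least two. This remains true when the bubble carries the marked point. Indeed, the loss of the condition on $\Omega$ gains two dimensions. But either the bubbles have total Chern number at least two, or the main component must meet the codimension two locus swept out by spheres of Chern number one. So for generic data there is no bubbling, apart from the degeneration of the domain in (4).

(1) Consider the one-dimensional spaces defining $\iota$. Besides broken trajectories, they have ends where $\sigma(w(0))\to0$. Taking polar coordinates in $\sigma$, these ends correspond to the triples
\begin{equation}\label{eq:triples}
(w,v,t)\quad\text{with}\quad\sigma(w(0))=0,\quad v(0,t)\in\Omega.
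\end{equation}
Along the one-dimensional spaces defining $\kappa$, the weight $\nu$ jumps by $\pm1$ at exactly the same triples. In both cases the sign of a triple is its sign as a transverse solution of \eqref{eq:triples}, up to a universal factor. Reversing the coorientation of $\{\sigma=0\}$ changes the signs of $\kappa$ and $U$, but not that of $\iota$. We choose it so that the two contributions cancel. Then $\nabla$ is a chain map.

Multiplying the input by $q^d$ adds $d$ to every weight, which gives the second assertion.

(2) Take a second generic linear form $\sigma'$, with cap product $U'$. Add to the definitions of $\iota$ and $\kappa$ a parameter $R\in\R$ and the condition $\sigma'(w(R))=0$. The cancellation in (1) is unaffected. The new ends $R\to\pm\infty$ give $U'\nabla$ and $\nabla U'$. A path from $\sigma$ to $\sigma'$, through forms that are nonzero at the critical points, gives a homotopy from $U$ to $U'$.

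(3) Local trajectories avoid $\Omega$. So $\iota=0$, and every weight is $\nu(\bar x)$.

(4) Add to the moduli spaces defining $\Psi$ a parameter $R\in\R$. Imposing $\sigma(w(R))=0$ shows that $\Psi$ is $u$-linear.

Next impose the conditions defining $\iota$ and $\kappa$ on the circle $s=R$. Here the weight is the intersection number of $\Omega$ with the disc $s\le R$. The ends where $\sigma\to0$ again cancel the jumps of the weight. The ends $R\to+\infty$ give $\nabla\Psi$.

As $R\to-\infty$ the disc shrinks to a point outside $\Omega$, so the weighted spaces contribute nothing. In the other spaces the marked point collides with the centre of the plane. This produces a sphere, possibly constant, that meets the input, $\Omega$ and the plane. The condition on $t$ fixes the gluing angle, so each rigid configuration of this kind is the limit of exactly one end. This is the degeneration used in \cite{Sei18,SW}. The piece of $w$ near $s=R$ is subject to no condition in the limit, so it is constant in a rigid configuration. These ends therefore give $\Psi(c_1*b)$.

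We have shown that $\nabla\Psi(b)=\Psi(c_1*b)$ for $b\in H^*(M;\F)\otimes H^*(B;\F)$. The general case follows from (1).
\end{proof}

On a homogeneous cohomology class $e$, define
$$\D e=\tfrac12|e|\,ue-\nabla e.$$
By Proposition \ref{prop:conn}, $\D$ commutes with $q^N$ and satisfies $\D u=u\D+u^2$. So $\D$ descends to the quotient $q^N=1$. There $\Psi$ identifies it with the operator \eqref{eq:qconn} on the summand $H^*(M;\F)[u]/u^r$.

\section{The connection for long iterates}\label{sec:iter}

From now on $\phi$ is the time-one map of $H$, and has finitely many periodic points.

\subsection{The choice of iterate}
It suffices to prove the theorems for an iterate $\phi^j$. Indeed, $S\mapsto\bigcup_{0\le i<j}\phi^iS$ is a continuous map from $\phi^j$-invariant sets to $\phi$-invariant sets. Moreover, points whose mean indices have an irrational difference lie on different orbits of $\phi$.

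We may therefore assume the following. All periodic points are fixed. Every orbit with a contractible iterate is contractible. The hypothesis of (L1) holds at every fixed point.

Let $P$ be the set of fixed points with contractible orbit. Choose cappings, and put $\delta_x=\delta(\bar x)$. After a further iteration, the closed subgroup $T\subset(\R/\Z)^P$ generated by $(\delta_x/N)_{x\in P}$ is connected. Then any $\delta_x$ or $\delta_x-\delta_y$ that is rational lies in $N\Z$. By changing the cappings we arrange that
\begin{equation}\label{eq:rational}
\delta_x\in\Q\ \Rightarrow\ \delta_x=0,\qquad\delta_x-\delta_y\in\Q\ \Rightarrow\ \delta_x=\delta_y.
\end{equation}

Choose an integer vector $(\lambda_x)$ in the Lie algebra of $T$ such that $\lambda_x\ne0$ whenever $\delta_x\ne0$, and $\lambda_x\ne\lambda_y$ whenever $\delta_x\ne\delta_y$. This only requires avoiding finitely many proper subspaces. Also fix an integer $m$ with $m\ge2\sum_{x\in P}\dim HF_{loc}(\bar x)$ over every field.

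So far nothing depends on $p$. We now take $p$ large in terms of these data, and set
$$r=\lfloor\log p\rfloor,\qquad L=\begin{cases}r&\text{if }N\ge2,\\0&\text{if }N=1.\end{cases}$$
The point $(L\lambda_x/p)$ lies in $T$. So there are arbitrarily large $k'$ for which each $k'\delta_x/N$ is within $p^{-2}$ of $L\lambda_x/p$ modulo $\Z$. Fix one, and let $k=pk'$. Then
\begin{equation}\label{eq:recurrence}
k\delta_x=n_x+\epsilon_x,\qquad n_x\in N\Z,\qquad n_x\equiv NL\lambda_x\ (\mathrm{mod}\ p),\qquad|\epsilon_x|\le N/p.
\end{equation}
By \eqref{eq:rational}, $\epsilon_x=\epsilon_y$ if and only if $\delta_x=\delta_y$.

The capped orbit $\hat x=q^{-n_x}\bar x^k$ has $\delta(\hat x)=\epsilon_x$ and $\mathcal A(\hat x)=k\ell(x)+\epsilon_x$. Choose $\Omega$ disjoint from the orbits in $P$. Since $p$ divides $k$,
\begin{equation}\label{eq:nu}
\nu(q^d\hat x)=d-n_x+k\nu(\bar x)\equiv d-n_x\pmod p.
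\end{equation}

\subsection{Levels and chains}

\begin{defn}
For distinct $x,y\in P$, write $x\prec y$ if $\ell(x)=\ell(y)$ and there is a broken Floer trajectory of $(H,J)$ from $x^k$ to $y^k$ with energy $\epsilon_y-\epsilon_x$.
\end{defn}

Such an energy is positive, so $\prec$ is a strict partial order. It depends on $p$.

\begin{lemma}\label{lem:chain}
Suppose that for infinitely many $p$ there is a chain $x_1\prec\dots\prec x_j$, where $j\ge2$. Then $\phi$ has $j$ fixed points satisfying (1) and (2) of Theorem \ref{thm:main}, none of which is locally maximal.
\end{lemma}
\begin{proof}
We may assume that the chain does not depend on $p$. Its total energy is at most $2N/p$, so Lemma \ref{lem:limit} gives (1). The $\epsilon_{x_i}$ are distinct, so \eqref{eq:rational} gives (2). On the connected family, the distance to $\{x_i\}$ takes the value $0$ and also a positive value. It therefore takes all small positive values, so $x_i$ is not locally maximal.
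\end{proof}

We say that \emph{chains are short} if every chain has fewer than $\max(N,2)$ elements. It remains to show that this cannot hold for all large $p$.

With $p$ and $k$ fixed, take $(G,J_{w,t})$ very close to $(H,J)$. For $d\in N\Z$, let the \emph{cluster} $(x,d)$ consist of the capped orbits of $G$ near $q^d\hat x$. They have degree in $[2d,2d+2n]$, and action close to $k\ell(x)+d+\epsilon_x$.

Suppose that $\ell(x)=\ell(y)$. Then a solution of \eqref{eq:floer} from $(x,0)$ to $(y,d)$ is of one of three kinds:
\begin{equation}\label{eq:kinds}
\text{it is local;}\qquad\text{or }\ d=0\text{ and }x\prec y;\qquad\text{or }\ d\ge N.
\end{equation}
Here local means that $(y,d)=(x,0)$ and that the solution stays near $x^k$. To see this, note that $d\ge0$ by comparing actions. If $d=0$, the energy is too small for bubbling. If such solutions exist for arbitrarily small perturbations, then they converge to a broken trajectory of $(H,J)$ with energy $\epsilon_y-\epsilon_x$, which is constant when $x=y$.

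\begin{lemma}
The span $C^{\ge a}$ of the clusters of level at least $a$ is a subcomplex of $C$. It is preserved by $U$, by $\nabla$, and by the homotopy of Proposition \ref{prop:conn}(2).
\end{lemma}
\begin{proof}
These operations have degree at most three, and do not lower the Morse index in $B$. So a term from $(x,0)$ to $(y,d)$ has $d\le n+2$. Comparing actions gives $k(\ell(y)-\ell(x))\ge-n-3$. Since $k\ge p$ is large and there are finitely many levels, $\ell(y)\ge\ell(x)$.
\end{proof}

Let $C^a=C^{\ge a}/C^{>a}$, which is finite-dimensional in each degree. Let $V$ and $V^a$ be the quotients of $H^*(C)$ and $H^*(C^a)$ by $q^N=1$. They carry the operators $u$ and $\D$.

Let $E(x,d)$ be the local equivariant cohomology of the cluster $(x,d)$. By Lemma \ref{lem:local}, it is a free $\F[u]/u^r$-module with generators in degrees $[2d,2d+2n+1]$. By Proposition \ref{prop:conn}(3) and \eqref{eq:nu}, $\nabla$ acts on it as $(d-n_x)u$.

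\begin{lemma}\label{lem:degen}
Suppose that $N\ge2$, or that chains are short. Then in each degree $H^*(C^a)$ has the same dimension as $\bigoplus_{\ell(x)=a}\bigoplus_dE(x,d)$.
\end{lemma}
\begin{proof}
Filter $C^a$ by $d+\epsilon_x$ if $N\ge2$, and by $d$ if $N=1$. By \eqref{eq:kinds}, the first page of the spectral sequence is the stated direct sum. Consider the first nonzero differential, and a component $f:E(x,0)\to E(y,d)$ of it. Either $d>0$, or else $d=0$, $N\ge2$ and $\lambda_x\ne\lambda_y$.

The map $f$ commutes with $u$ and with $\nabla$. Hence
$$\bigl(d+NL(\lambda_x-\lambda_y)\bigr)\,uf=0.$$
The images of the generators under $f$ have degree at most $2n+2$. So $f=0$ if $d>n+1$.

If $d\le n+1$, the integer in brackets is nonzero and of size $O(\log p)$. It is therefore invertible in $\F$, and $f$ takes values in $u^{r-1}E(y,d)$. That submodule lies in degrees at least $2r-2>2n+2$. So $f$ vanishes on the generators, and again $f=0$.
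\end{proof}

\subsection{The triangular form}

\begin{prop}\label{prop:triang}
Suppose that chains are short. Then each $V^a$ is free over $\F[u]/u^r$, and the ranks add up to at most $m$. Each $V^a$ has an ordered basis $(e_i)$, represented by homogeneous classes with $0\le|e_i|\le2n+1$, such that
\begin{equation}\label{eq:triang}
\D e_i\in(\alpha_iu-\gamma_i)e_i+\sum_{i'>i}\F[u]\,e_{i'},\qquad\alpha_i,\gamma_i\in\F.
\end{equation}
\begin{enumerate}
\item If $N\ge2$, then $\gamma_i=0$. Moreover $e_i$ lifts a generator of some $E(x,0)$, and $\alpha_i=\frac12|e_i|+NL\lambda_x$.
\item If $N=1$, then $\alpha_i=\frac12|e_i|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h(x)$ be the number of steps in a longest chain ending at $x$. Then $0\le h(x)\le\max(N-2,0)$. Filter $C^a$ by giving the cluster $(x,d)$ the value $d+h(x)$. By \eqref{eq:kinds}, every solution that is not local strictly raises this value. The first page is again $\bigoplus E(x,d)$, so the spectral sequence degenerates by Lemma \ref{lem:degen}.

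Lift homogeneous bases of the $E(x,0)$ to $H^*(C^a)$. The lifts form a basis over $\Lambda[u]/u^r$. If the lift $e$ belongs to $x$, then
$$\D e=\bigl(\tfrac12|e|+n_x\bigr)ue+(\text{a linear combination of terms }u^jq^de'),$$
where $e'$ belongs to some $y$ and $\rho:=d+h(y)-h(x)\ge1$.

Put $g(e)=\frac12|e|-h(x)$. Since $|e|+2=2j+2d+|e'|$, we have
$$g(e')=g(e)+1-j-\rho\le g(e),$$
with equality only if $j=0$ and $\rho=1$.

Suppose that $N\ge2$. If $d\ge N$, then $\rho\ge N-(N-2)=2$. So equality forces $d=0$ and $h(y)=h(x)+1$. Order the basis by decreasing $g$, and then by increasing $h$. This gives (1), by \eqref{eq:recurrence}.

Suppose that $N=1$. Then $h=0$ and $n_x\equiv0$ mod $p$. Order the basis by decreasing degree. The terms that preserve the degree of the basis element form a constant matrix over $\F$. Since $\F$ is algebraically closed, we can make this matrix triangular. This gives (2).
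\end{proof}

\begin{corollary}\label{cor:flag}
Suppose that chains are short, and let $Q=H^{even}(M;\F)[u]/u^r$. There are $\D$-invariant $\F[u]$-submodules
$$Q=Q_0\supset Q_1\supset\dots\supset Q_m=0$$
such that $Q_i/Q_{i+1}$ is generated by one element $g_i$, with $\D g_i=(\alpha_iu-\gamma_i)g_i$. If $N\ge2$, all $\gamma_i$ vanish. If $N=1$, each $\alpha_i$ is the residue of an integer in $[0,n+r]$.
\end{corollary}
\begin{proof}
The images of the $H^*(C^{\ge a})$ filter $V$, and the successive quotients are subquotients of the $V^a$. Refine this filtration using \eqref{eq:triang}, take even parts, and intersect with $\Psi(Q)\subset V$. Each resulting quotient is a subquotient of a cyclic module whose generator satisfies $\D e=(\alpha u-\gamma)e$. It is generated by some $u^je$ with $0\le j\le r$, and $\D(u^je)=((\alpha+j)u-\gamma)u^je$.
\end{proof}

\section{Minimal Chern number at least two}\label{sec:two}

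In this section $N\ge2$. Put $D=m(n+1)$, and consider the polynomial of degree $D$
$$b(t)=\prod_{i=0}^{m-1}(t+i)^{n+1}.$$
The relation $\partial u=u(\partial+1)$ gives
\begin{equation}\label{eq:factorial}
u^{-s}\D^s=\partial(\partial+1)\cdots(\partial+s-1).
\end{equation}
Hence $\beta=u^Db(\partial)$ is a linear combination of the $u^{D-s}\D^s$ with $0\le s\le D$. In particular it acts on $V$ and on each $V^a$. If $\D e=\alpha ue$, then $\beta(u^je)=b(j+\alpha)u^{j+D}e$.

\begin{lemma}\label{lem:ode}
If chains are short, then $\beta(1)=0$ in $Q$.
\end{lemma}
\begin{proof}
Corollary \ref{cor:flag} gives $\D(u^jQ_i)\subset u^{j+1}Q_i+u^jQ_{i+1}$. Therefore $\D^s1\in u^{s-m+1}Q$ for $s\ge m-1$. Since $r>D$, it follows from \eqref{eq:factorial} that the Laurent polynomial $b(\partial)1$ involves no power of $u$ below $u^{1-m}$.

Give $u^jH^{2i}(M;\F)$ the weight $i+j\in\Z$. We have just shown that every term of $b(\partial)1$ has weight at least $1-m$.

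The operator $\partial$ is a sum of three parts. The first is multiplication by the weight. The second is $-u^{-1}c_1\cup$, which preserves the weight and whose $(n+1)$-st power vanishes. The third is the quantum correction, which lowers the weight. So $(\partial+i)^{n+1}$ maps elements of weight at most $-i$ to elements of weight at most $-i-1$.

The unit has weight $0$, so every term of $b(\partial)1$ has weight at most $-m$. Hence $b(\partial)1=0$.
\end{proof}

Let $a_0$ be the lowest level at which some point has nonzero local Floer cohomology. The complexes $C^a$ with $a<a_0$ are acyclic. So the projection $C\to C/C^{>a_0}$ induces a map $V\to V^{a_0}$ that commutes with $u$ and $\D$. Let $y\in V^{a_0}$ be the image of $\Psi(1)$.

\begin{lemma}\label{lem:unit}
$y\notin uV^{a_0}$.
\end{lemma}
\begin{proof}
Suppose otherwise, and apply the restriction. Then the unit of the ordinary Floer cohomology of the $k$-th iterate $H^{\#k}$ is represented by a cocycle supported on levels above $a_0$. In particular there is more than one level. Let $\eta>0$ be the smallest gap between two levels.

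For any iterate $H^{\#K}$, a generator of degree $i$ and level $a$ has action within $c_0=n+1$ of $Ka+i/2$. So Lemma \ref{lem:KS} applies to $F=H^{\#k}$ with $c=k(a_0+\eta)-c_0-1$.

Keeping $p$ and $k$ fixed, choose a much larger $K$ that also satisfies the conditions imposed on $k$. By Lemma \ref{lem:degen}, the equivariant complex of level $a_0$ for $H^{\#K}$ is not acyclic. By the index filtration, the ordinary complex of level $a_0$ then has nonzero cohomology in some degree $i$. Put
$$s=Ka_0+i/2-c_0-1,\qquad I=(s,\,s+K\eta/2).$$

In degrees $i-1$, $i$ and $i+1$, each of the windows $I$ and $I-c_F$ contains exactly the generators of level $a_0$. So $HF^I(H^{\#K})\to HF^{I-c_F}(H^{\#K})$ is nonzero in degree $i$. By Lemma \ref{lem:KS}, $H^{\#(K+k)}$ has a generator of degree $i$ with action in $I+c$.

The left end of $I+c$ is $(K+k)a_0+i/2+k\eta-2c_0-2$. Since $p$ is large, $k\eta>3c_0+2$. So generators of degree $i$ and level at most $a_0$ lie below this window. Those of higher level have action at least $(K+k)(a_0+\eta)+i/2-c_0$, and lie above it. This is a contradiction.
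\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:chain}, it is enough to show that chains are not short when $p$ is large. Suppose that they are. Lemma \ref{lem:ode} gives $\beta(y)=0$.

Write $y=\sum_iy_i(u)e_i$ in the basis of Proposition \ref{prop:triang}. Let $j_i$ be the order of vanishing of $y_i$, with $j_i=\infty$ if $y_i=0$. By Lemma \ref{lem:unit}, some $j_i$ is zero. Choose $i$ to minimise $j_i+(D+1)i$. Then
$$j_i\le(D+1)m,\qquad j_{i'}>j_i+D\quad\text{for all }i'<i.$$

The operators $u$ and $\D$ are triangular and do not lower the order of vanishing. Also $j_i+D<r$. So the coefficient of $u^{j_i+D}e_i$ in $\beta(y)$ is a nonzero multiple of $b(j_i+\alpha_i)$. Hence $b(j_i+\alpha_i)=0$.

Let $x$ be the point to which $e_i$ belongs. For some $0\le j<m$ we have
$$2j+2j_i+|e_i|+2NL\lambda_x\equiv0\pmod p.$$
The left side is an integer of size $O(\log p)$, so it is zero. Its first three terms are bounded independently of $p$, while $L=\lfloor\log p\rfloor$. Thus $\lambda_x=0$, and so $\delta_x=0$. The first three terms are also nonnegative, so $|e_i|=0$.

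By Lemma \ref{lem:local}, $HF^0_{loc}(\hat x)\ne0$, and $\delta(\hat x)=0$. Now (L3) gives infinitely many periodic points, which is a contradiction.
\end{proof}

\begin{rmk}
The residues in \eqref{eq:recurrence} matter in the last step. With $L=0$ we would only find an orbit with cohomology in degree zero and mean index close to zero. An irrational rotation of $S^2$ has such orbits.
\end{rmk}

\section{Minimal Chern number one}\label{sec:one}

\begin{proof}[Proof of Theorem \ref{thm:one}]
By Lemma \ref{lem:chain}, we may suppose that chains are short for all large $p$. This condition does not involve the character. We show that $M$ is of unipotent type.

Let $\zeta:H_2(M;\Z)\to\overline\Q^\times$. Its values generate a finitely generated subring of $\overline\Q$, which maps to $\overline\F_p$ for all large $p$. Use the resulting characters in Section \ref{sec:iter}. Corollary \ref{cor:flag} gives, for each large $p$, generators $g_0,\dots,g_{m-1}$ of $Q$ and polynomials $f_{ii'}$ such that
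\begin{equation}\label{eq:final}
\D g_i=(\alpha_iu-\gamma_i)g_i+\sum_{i'>i}f_{ii'}(u)g_{i'}\pmod{u^r}.
\end{equation}
Here $\alpha_i=\alpha_i(p)$ is an integer of size $O(\log p)$.

Let $\K$ be a nonprincipal ultraproduct of the fields $\overline\F_p$. It is algebraically closed of characteristic zero. Embed $\overline\Q$ in it compatibly with the reductions of $\zeta$. For large $p$ the group $H^*(M;\Z)$ has no $p$-torsion, and $r\to\infty$ with $p$.

We may therefore take the ultraproduct of \eqref{eq:final}, one coefficient at a time. This gives elements of $H^{even}(M;\K)[[u]]$ that satisfy \eqref{eq:final} exactly. They generate modulo $u$, so they generate. After inverting $u$, the quantum connection over $\K((u))$ is an iterated extension of some of the connections $u\partial_u+\alpha_i-\gamma_i/u$.

By the formal classification of connections \cite[Chapter 3]{PS}, the irreducible constituents over $\overline\Q((u))$ remain irreducible over $\K((u))$. A connection of rank one is classified by its polar part and by its residue modulo $\Z$. So the constituents have rank one, and those $\alpha_i$ and $\gamma_i$ that occur are algebraic.

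Suppose that $f(\alpha_i)=0$ with $0\ne f\in\Z[t]$. Then $p$ divides $f(\alpha_i(p))$ for a set of primes in the ultrafilter. But $|f(\alpha_i(p))|<p$ for large $p$, so $f(\alpha_i(p))=0$. Hence $\alpha_i(p)$ is constant on a set in the ultrafilter, and $\alpha_i\in\Z$. Thus $M$ is of unipotent type.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Everything is clear if $\phi$ has infinitely many periodic points. Otherwise we apply the theorems, and (2) is immediate.

As in Lemma \ref{lem:chain}, there are compact invariant sets at every small positive distance from one of the periodic orbits. Only finitely many of them can be contained in a given finite set. The others contain orbits outside that set which are not dense. This gives (1).

At least one of the orbits has irrational mean index. So it has a multiplier on the unit circle that is not a root of unity. This gives (3).
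\end{proof}

\begin{exmpl}
Suppose that $n$ is odd, and that for some $\zeta$ the operator $c_1*$ has a simple eigenvalue $c$ on $H^{even}(M)$, with eigenvector $e$. Then $M$ is not of unipotent type.

Indeed, $c_1*$ is self-adjoint for the Poincar\'e pairing, so $\langle e,e\rangle\ne0$. Splitting the connection formally by eigenvalues gives a rank one summand $u\partial_u+\alpha-c/u$, with $\alpha=\langle\mu e,e\rangle/\langle e,e\rangle$. The adjoint of $\mu$ is $n-\mu$, so $\alpha=n/2\notin\Z$.
\end{exmpl}

\begin{exmpl}
The twisting is useful when $n$ is even. By the toric mirror theorem \cite{Giv98}, the twisted quantum connections of the monotone one-point blow-up of $\mathbb{CP}^2$ include the Gauss--Manin systems of $x+y+axy+(xy)^{-1}$, for $a\in\overline\Q^\times$. When $a=-3\cdot4^{-4/3}$, this function has an $A_2$ singularity at $x=y=4^{1/3}$. The monodromy of that singularity has non-real eigenvalues, so Theorem \ref{thm:one} applies.
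\end{exmpl}

\begin{rmk}
When $N=1$ the constants $\gamma_i$ in \eqref{eq:triang} need not vanish, and the proof of Lemma \ref{lem:ode} breaks down. This is why manifolds of unipotent type are left open.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{All} S. Allais. On periodic points of Hamiltonian diffeomorphisms of $\mathbb{CP}^d$ via generating functions. arXiv:2004.02165.

\bibitem{BSWX} S. Bai, E. Shelukhin, N. Wilkins and G. Xu. Quantum Steenrod powers and Hamiltonian maps. arXiv:2607.25960.

\bibitem{CP} D. Cristofaro-Gardiner and R. Prasad. Low-action holomorphic curves and invariant sets. arXiv:2401.14445.

\bibitem{FH} J. Fish and H. Hofer. Feral curves and minimal sets. \emph{Ann. of Math.} 197, 2023.

\bibitem{GG09} V. Ginzburg and B. G\"urel. Action and index spectra and periodic orbits in Hamiltonian dynamics. \emph{Geom. Topol.} 13, 2009.

\bibitem{GG10} V. Ginzburg and B. G\"urel. Local Floer homology and the action gap. \emph{J. Symplectic Geom.} 8, 2010.

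\bibitem{GG14} V. Ginzburg and B. G\"urel. Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms. \emph{Duke Math. J.} 163, 2014.

\bibitem{GG18} V. Ginzburg and B. G\"urel. Hamiltonian pseudo-rotations of projective spaces. \emph{Invent. Math.} 214, 2018.

\bibitem{Giv95} A. Givental. Homological geometry I. Projective hypersurfaces. \emph{Selecta Math.} 1, 1995.

\bibitem{Giv98} A. Givental. A mirror theorem for toric complete intersections. In \emph{Topological field theory, primitive forms and related topics}, Progr. Math. 160. Birkh\"auser, 1998.

\bibitem{KS} A. Kislev and E. Shelukhin. Bounds on spectral norms and barcodes. \emph{Geom. Topol.} 25, 2021.

\bibitem{LY} P. Le Calvez and J.-C. Yoccoz. Un th\'eor\`eme d'indice pour les hom\'eomorphismes du plan au voisinage d'un point fixe. \emph{Ann. of Math.} 146, 1997.

\bibitem{PS} M. van der Put and M. Singer. \emph{Galois theory of linear differential equations}. Springer, 2003.

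\bibitem{Sch} M. Schwarz. A quantum cup-length estimate for symplectic fixed points. \emph{Invent. Math.} 133, 1998.

\bibitem{Sei15} P. Seidel. The equivariant pair-of-pants product in fixed point Floer cohomology. \emph{Geom. Funct. Anal.} 25, 2015.

\bibitem{Sei18} P. Seidel. Connections on equivariant Hamiltonian Floer cohomology. \emph{Comment. Math. Helv.} 93, 2018.

\bibitem{SW} P. Seidel and N. Wilkins. Covariant constancy of quantum Steenrod operations. \emph{J. Fixed Point Theory Appl.} 24, 2022.

\bibitem{SZ} E. Shelukhin and J. Zhao. The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology. \emph{J. Symplectic Geom.} 19, 2021.

\bibitem{W} N. Wilkins. Quantum Steenrod squares and the equivariant pair-of-pants in symplectic cohomology. arXiv:1810.02738.

\end{thebibliography}

\end{document}
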